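\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\newcommand{\BC}{\mathbb C}\newcommand{\BE}{\mathbb E}\newcommand{\BH}{\mathbb H}
\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\wh}{\widehat}\newcommand{\ol}{\overline}\newcommand{\bsl}{\backslash}
\newcommand{\pair}[1]{\langle #1\rangle}
\newcommand{\pr}{\mathrm{pr}}\newcommand{\NT}{\mathrm{NT}}\newcommand{\ep}{\epsilon}
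\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Griff}{Griff}\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[Modified diagonal cycles of Shimura curves]{Modified diagonal cycles of Shimura curves modulo algebraic equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a Shimura curve of sufficiently large genus $g$. We show that the translates of its modified diagonal cycle by correspondences span a subspace of dimension at least $cg^2$ in the Griffiths group of $X^3$. The constant $c>0$ and the bound on the genus depend neither on the totally real field, nor on the quaternion algebra, nor on the level. In particular, the modified diagonal cycle is torsion modulo algebraic equivalence for only finitely many Shimura curves. This strengthens a theorem of Qiu on hyperelliptic Shimura curves and the finiteness statements that he conjectured.
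\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $B$ be a quaternion algebra over a totally real field $F$, split at exactly one real place. A \emph{congruence Fuchsian group} is a discrete subgroup $\Gamma\subset\mathrm{PSL}_2(\BR)$ containing the image of a principal congruence subgroup of the norm one group of some such $B$. We call the smooth compactification of $\Gamma\bsl\BH$ a \emph{Shimura curve}. Elliptic points and cusps are allowed, so all modular curves and all Atkin--Lehner quotients are included.

To a curve $X$ of genus $g\geq2$ and a divisor $e$ of degree $1$, Gross and Schoen \cite{GS} attach the homologically trivial $1$-cycle
$$\Delta_e=\Delta_{123}-\Delta_{12}-\Delta_{23}-\Delta_{31}+\Delta_1+\Delta_2+\Delta_3$$
on $X^3$. Here $\Delta_I$ is diagonal in the coordinates in $I$ and equal to $e$ in the others. We always take $(2g-2)e$ to be canonical. If $X$ is hyperelliptic, $\Delta_e$ is torsion in the Chow group.

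Qiu \cite[Theorem 1.2.1]{Qiu} proved that there are finitely many hyperelliptic Shimura curves. He conjectured the same for the \emph{critical} ones, for which $\Delta_e$ is torsion in the Chow group, and for the smaller class of \emph{auto-critical} ones, defined by the absence of invariant trilinear forms \cite[Conjectures 1.2.2, 1.3.1]{Qiu}. For the latter class, he showed that finitely many quaternion algebras occur \cite[Theorem 1.3.2]{Qiu}.

Subsequent work has concentrated on modular curves. Kerr, Li, Qiu and Yang \cite{KLQY} treated the groups $\Gamma_1(2N)\cap\Gamma(2)$, Lupoian and Rawson \cite{LR} the curves $X_0(N)$, and Grube \cite{Gru} the curves $X_0^+(p)$. Jorgenson, Kramer, Smajlovi\'c and Spilioti \cite{JKSS} found the asymptotics of the height of $\Delta_e$ on $X_0(N)$ for square-free $N$ prime to $6$. These results detect $\Delta_e$ modulo rational equivalence. For a different approach, through primes of bad reduction, see Shnidman and Sweeting \cite{SS}.

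\subsection{}
We work modulo algebraic equivalence, and with all Shimura curves at once. Let $\Griff(X^3)$ be the group of homologically trivial $1$-cycles modulo algebraic equivalence. Define
$$r(X)=\dim_\BQ\ \mathrm{span}\,\{(T_1\otimes T_2\otimes T_3)\Delta_e\}\quad\text{in }\Griff(X^3)\otimes\BQ,$$
where the $T_i$ run over the self-correspondences of $X$. Put $r(X)=0$ if $g\le1$. Thus $r(X)=0$ for hyperelliptic curves, and more generally for critical curves.

\begin{thm}\label{thm:main}
There are absolute constants $c>0$ and $g_0$ such that every Shimura curve $X$ of genus $g\geq g_0$ satisfies
$$r(X)\geq cg^2.$$
\end{thm}

Up to conjugation, there are finitely many congruence Fuchsian groups of bounded genus \cite{LMR,Qiu}. So we obtain the following.

\begin{cor}\label{cor:main}
For every $r\geq0$, only finitely many congruence Fuchsian groups, up to conjugation, give a Shimura curve with $r(X)\leq r$. In particular, $\Delta_e$ has infinite order modulo algebraic equivalence for all but finitely many Shimura curves.
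\end{cor}

Auto-critical curves of genus at least $2$ are critical \cite{QZ}. Hence the case $r=0$ already implies the finiteness assertions in the two theorems and the two conjectures of Qiu quoted above.

\begin{rmk}
(1) For $X_0(p)$, the endomorphism algebra of the Jacobian has dimension $g$, so $r(X)\leq g^3$. We expect $g^3$ to be the true order of magnitude, but do not prove it.

(2) We use a convergence theorem of Fr\k{a}czyk and Raimbault \cite{FR} that comes without a rate. So we get no value for $g_0$, and the computability assertions in Qiu's conjectures are not addressed.
\end{rmk}

\subsection{}
Let $h(X)=\pair{\Delta_e,\Delta_e}$ be the Beilinson--Bloch height, and let $\omega_a^2$ be the admissible self-intersection of the dualizing sheaf \cite{Zh93}, both divided by the degree of a field of definition. The first half of the proof of Theorem \ref{thm:main} is the following bound. Since $h(X)\leq\frac{2g+1}{2g-2}\omega_a^2$ by \cite{Zh10,Cin}, it is sharp up to the constant.

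\begin{thm}\label{thm:heightintro}
There is an absolute constant $c>0$ such that $h(X)\geq c(\omega_a^2+g)$ for every Shimura curve of sufficiently large genus.
\end{thm}

We start from Zhang's expression \cite{Zh10} of $h(X)$ as an intersection number on $X^2$. As in the work of de Jong \cite{dJ} and Wilms \cite{Wil}, positivity comes from the arithmetic Hodge index theorem. We apply it on the divisor of a small auxiliary section vanishing along the diagonal, in the spirit of Vojta \cite{Voj}. The reduction graphs may be arbitrary in this argument, which is why wild levels cause no difficulty. At the archimedean places we compare $X$ with the hyperbolic plane, using ideas of Hwang and To \cite{HT}; see also \cite{JKSS}.

In the second half, we split $\Delta_e$ into $g^3$ components and bound the mean square of their heights. Algebraically trivial components can have nonzero height. Following the principle of Griffiths and Harris \cite{Har} that such cycles do not see $H^{3,0}$, we show that they cannot account for $h(X)$.

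\subsection{}
Section \ref{sec:heights} collects formulas for heights. Section \ref{sec:arch} contains the archimedean estimates. Theorem \ref{thm:heightintro} is proved in Section \ref{sec:lower}, and Theorem \ref{thm:main} in Section \ref{sec:rank}. A computation at finite places is left to the appendix.

Implied constants are absolute unless indicated by a subscript. The notation $o(\cdot)$ refers to $g\to\infty$ with the auxiliary parameters fixed, and is uniform over all Shimura curves.

\section{Heights of modified diagonal cycles}\label{sec:heights}

In this section, $X$ is any curve of genus $g\geq2$ over a number field $K$, with Jacobian $J$. We enlarge $K$ whenever convenient; in particular $X$ has split semistable reduction. Intersection numbers are divided by $[K:\BQ]$, and every sum $\sum_v$ over places carries the weights $[K_v:\BQ_v]/[K:\BQ]$.

\subsection{Adelic line bundles}
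We use integrable adelic line bundles \cite{Zh95} with real coefficients, written additively. A real number, or a function at one place, is regarded as a metric on the trivial bundle through $-\log\|1\|$. For a section $s$ of $L$ on $X^2$, we have the induction formula \cite{CT}
\begin{equation}\label{eq:ind}
L\cdot M\cdot M'=(M\cdot M')|_{\dv s}-\sum_v\int\log\|s\|_v\,c_1(M)c_1(M'),
\end{equation}
and similarly on curves. Geometric intersection numbers on $X^2$ are written $(\ ,\ )$. The degree $\deg Y$ of a curve $Y\subset X^2$ is the sum of the degrees of its two projections.

Let $E=\End(J)\otimes\BR$, with Rosati involution $*$ and with the trace $\tr$ of its action on $H^1(X,\BR)$. For $T\in E$, pulling back the canonically metrized Poincar\'e bundle gives a bundle $\wh T$ on $X^2$ with height function $-\pair{T(x-e),y-e}_\NT$. Its underlying class is a correspondence inducing $T$. We write $\wh t$ for $\wh1$; its underlying class is $\Delta-e\times X-X\times e$, where $\Delta\subset X^2$ is the diagonal. Put
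$$\theta_T=-\tfrac12\wh T|_\Delta,\qquad\theta=\theta_{\mathrm{id}},\qquad A=\pr_1^*\theta+\pr_2^*\theta.$$
Then $\theta_T=\theta_{T^*}$ has degree $\frac12\tr T$, and it is nef if $T=T^*\geq0$. The class underlying $\theta$ is $ge$, and $\omega_a^2=4(1-1/g)\theta^2$.

The bundle $\wh T$ is flat on the fibers of both projections. So for bundles $L,L'$ on $X$ we have $c_1(\wh T)c_1(\pr_i^*L)=0$ and $\wh T\cdot\pr_i^*L\cdot\pr_i^*L'=0$. Since the Deligne pairing of flat bundles is given by the Poincar\'e bundle,
\begin{gather}
\pr_1^*L\cdot\wh T\cdot\wh{T'}=-2L\cdot\theta_{T^*T'},\qquad\pr_2^*L\cdot\wh T\cdot\wh{T'}=-2L\cdot\theta_{TT'^*},\label{eq:LTT}\\
\pr_1^*L\cdot\pr_2^*L'\cdot\wh T=-\pair{T(L-(\deg L)e),\ L'-(\deg L')e}_\NT.\label{eq:LLT}
\end{gather}

\begin{thm}[{\cite[Theorem 2.3.5]{Zh10}}]\label{thm:Zhang}
For $T_1,T_2,T_3\in E$,
$$\pair{\Delta_e,(T_1\otimes T_2\otimes T_3)\Delta_e}=\wh T_1\cdot\wh T_2\cdot\wh T_3.$$
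In particular, $h(X)=\wh t^{\,3}$.
\end{thm}

\begin{thm}[Hodge index theorem, see \cite{YZ}]\label{thm:Hodge}
(1) If $L$ has degree $0$ on a curve, then $-L^2\geq\pair{L,L}_\NT\geq0$.

(2) Let $H$ be nef on $X^2$ with $(H,A)>0$. If $(M,H)=0$, then $M^2\cdot H\leq0$.
\end{thm}

In \cite{YZ}, the class underlying $H$ is big. To get (2), add a small positive multiple of $A$ to $H$, correct $M$ by a small multiple of $A$, and pass to the limit.

\subsection{Local invariants}\label{ss:local}
At each place $v$ we define an algebra $\cA_v$ with a positive involution and a trace, which receives $E$ compatibly with both. We also define a measure $\rho$ of total mass $1\in\cA_v$, with values in the positive symmetric elements.

If $v\mid\infty$, let $\cA_v=\End_\BC(\mathrm{Lie}\,J_v)$ with the real trace. Let $\rho=(\frac i2\omega_j\wedge\ol\omega_k)_{j,k}$, where the $\omega_j$ are an orthonormal basis of holomorphic forms on $X_v(\BC)$.

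If $v\nmid\infty$, let $\Sigma$ be the minimal skeleton of $X_v$, with the metric normalized by $|\cdot|_v$. Let $J^{\rm ab}$ be the abelian part of the reduction of $J$, and put
$$\cA_v=\End(J^{\rm ab})_\BR\times\End H_1(\Sigma,\BR),$$
with the trace on $H^1(J^{\rm ab})$ on the first factor and twice the usual trace on the second. For $x\in\Sigma$, let $\pi_x$ be the projector onto the Jacobian of the component corresponding to $x$; it vanishes for almost all $x$. Let $\xi(x)\in H_1(\Sigma,\BR)$ be the derivative of the tropical Abel--Jacobi map, so that $\pair{\xi(x),\xi(y)}$ is the kernel of the projector onto harmonic $1$-forms. Put $\rho=\sum_x\pi_x\delta_x+\xi(x)\xi(x)^*dx$.

In both cases $c_1(\theta)=\frac12\tr\rho=g\mu$, where $\mu$ is the admissible probability measure, and
\begin{equation}\label{eq:TT}
c_1(\wh T)c_1(\wh{T'})=-\tr\big(T\rho(dx)T'^*\rho(dy)\big).
\end{equation}
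For $v\mid\infty$, this is read off from the curvature of the Poincar\'e bundle. For $v\nmid\infty$, it is an identity of measures on the skeleton $\Sigma^2$ of $X_v^2$; see Lemma \ref{lem:MA}.

Call a linear operator $\mathsf L$ on the symmetric elements of $\cA_v$ a \emph{contraction} if it preserves positivity and satisfies
$$\mathsf L(1)\leq1,\qquad\tr\mathsf L(x)\leq\tr x\ \text{ for }x\geq0,\qquad\tr\mathsf L(x)^2\leq\tr x^2.$$
Then $\tr(\mathsf L\rho(dx)\rho(dy))$ is a positive measure whose marginals are at most $2g\mu$. For a function $\psi$ of two variables put
$$\varphi^{\mathsf L}(\psi)=\iint\psi(x,y)\tr\big(\mathsf L\rho(dx)\rho(dy)\big),\qquad\varphi(\psi)=\varphi^{\rm id}(\psi)=-\int\psi\,c_1(\wh t)^2.$$

Let $G=G_v$ be the Green function of $\mu$, with mean zero and singularity $-\log|x-y|_v$. Then $\varphi_v:=\varphi(G_v)\geq0$ is Zhang's invariant. The $G_v$ define a metric on $\cO(\Delta)$, and the resulting bundle is
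$$\wh\Delta=\wh t+A/g-\theta^2/g^2.$$
Indeed, the curvatures agree, and the constant is found by intersecting with $\pr_1^*\theta\cdot\pr_2^*\theta$. So \eqref{eq:ind} and \eqref{eq:LTT} give
\begin{equation}\label{eq:tTT}
\begin{split}
\wh t\cdot\wh T\cdot\wh{T'}={}&4\theta_T\cdot\theta_{T'}+\sum_v\int G_v\,c_1(\wh T)c_1(\wh{T'})\\
&+\frac2g\,\theta\cdot(\theta_{T^*T'}+\theta_{TT'^*})-\frac{\tr(T^*T')}{g^2}\,\theta^2.
\end{split}
\end{equation}
The case $T=T'=1$ is Zhang's formula
\begin{equation}\label{eq:h}
h(X)=(4+2/g)\,\theta^2-\sum_v\varphi_v.
\end{equation}

\section{Shimura curves over $\BC$}\label{sec:arch}

In this section, $X$ is the Shimura curve of a congruence Fuchsian group $\Gamma$. Distances $d(x,y)$, volumes, pointwise norms and $L^2$-norms are hyperbolic.

\subsection{Congruence Fuchsian groups}
The $R$-thin part of $\Gamma\bsl\BH$ consists of the points moved by at most $R$ by a nontrivial element of $\Gamma$. We need the following known results.

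\begin{thm}\label{thm:known}
(1) The curve $X$ is defined over $\ol\BQ$, and its Galois conjugates are Shimura curves \cite{DN,MS}.

(2) The spectrum of the Laplacian on functions of mean zero lies in $[3/16,\infty)$; see \cite{Vig}.

(3) For fixed $R$, the $R$-thin part has volume $o(g)$. Moreover $\vol(X)\sim4\pi g$ \cite[Theorem A, Proposition 4.1]{FR}.

(4) If $[F:\BQ]$ is large, the $1$-thin part has volume at most $\exp(-c[F:\BQ])\vol(X)$, with $c>0$ absolute \cite[Theorem D]{FHR}.

(5) Hyperbolic elements of $\Gamma$ have translation length $\gg1/[F:\BQ]$; this follows from the bound for Mahler measures in \cite{Dob}.
\end{thm}

For (1), write $X$ as a quotient of a curve of torsion-free principal level by a group of automorphisms preserving the cusps.

In \cite{FR}, congruence groups are defined through the adjoint group, but (3) follows in our generality. Indeed, choose an order $\cO$ normalized by $\Gamma$, and $N$ such that $\Gamma$ contains the norm one elements of $1+N\cO$. Adjoin to $\Gamma$ the orientation-preserving elements of $B^\times/F^\times$ that lie in the image of $(1+N\wh\cO)^\times$. The resulting group $\Gamma'$ is congruence in the sense of \cite{FR}, and contains $\Gamma$ as a normal subgroup with quotient killed by $2$. So the covolume of $\Gamma'$ tends to infinity with that of $\Gamma$. Finally, the proportion of the thin part can only decrease in a cover.

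\subsection{Bergman kernels}
Let $\cB(x,y)=\sum_j\omega_j(x)\ol{\omega_j(y)}$ be the Bergman kernel, and $b(x)=|\cB(x,x)|$. Thus $g\mu=b\,d\!\vol$, and $-c_1(\wh t)^2$ has density $2|\cB|^2$. Let $\cB_\BH$ be the Bergman kernel of $\BH$. With $r=\tanh(d/2)$, the radial part of $4\pi|\cB_\BH(x,y)|^2d\!\vol(y)$ is $2r\,dr$. Since $\tanh(d/4)=r/(1+\sqrt{1-r^2})$, we have
\begin{equation}\label{eq:integrals}
-\int_0^1\log\tanh(d/2)\,2r\,dr=\frac12,\qquad-\int_0^1\log\tanh(d/4)\,2r\,dr=1.
\end{equation}

\begin{lem}\label{lem:good}
There are subsets $X^\circ\subset X$ such that the following hold for every fixed $R$.

(1) If $X_R$ is the $R$-neighborhood of the complement of $X^\circ$, then $\int_{X_R}(1+b^2)\,d\!\vol=o(g)$.

(2) For $g$ large and $x\in X^\circ$, the $R$-ball about $x$ is embedded, and $|\cB(x,y)-\cB_\BH(x,y)|=o(1)$ uniformly for $d(x,y)\leq R$.

In particular, $\|b\|_2^2\ll g$.
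\end{lem}
\begin{proof}
We first claim that $b\ll[F:\BQ]^2$ everywhere. Let $\delta\leq1$ be a Margulis constant. Suppose that $x$ is moved by less than $\delta/2$ by a parabolic element or by an elliptic element of order at least $3$. Then the $\delta/4$-ball about $x$ maps into a component of the $\delta$-thin part which, with its cusp if any, is a disc in $X$. The form $g\mu$ is bounded by the Bergman form of this disc, so $b(x)\ll1$ by the Schwarz lemma. For any other $x$, a ball of radius $\gg1/[F:\BQ]$ maps at most two-to-one to $X$, by Theorem \ref{thm:known} (5). The mean value inequality then proves the claim. It also gives $b\ll1$ outside the $1$-thin part. By Theorem \ref{thm:known} (3) and (4), the integral of $b^2$ over any set of volume $o(g)$ is therefore $o(g)$.

Where the $R'$-ball is embedded, the difference between its Bergman kernel and $\cB$ is a positive semidefinite kernel on it. So $b\leq\frac1{4\pi}\coth^2(R'/2)$ at the center. As $\int b\,d\!\vol=g\sim\vol(X)/4\pi$, for fixed $\eta>0$ the set where $|b-\frac1{4\pi}|>\eta$ has volume $o(g)$. Its $R$-neighborhood has volume $o(g)$ as well, because $b$ is uniformly Lipschitz outside the $1$-thin part.

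Let $X^\circ$ be the set where the $R'$-ball is embedded and $|b-\frac1{4\pi}|\leq\eta$, with $R'\to\infty$ and $\eta\to0$ slowly enough. Then (1) holds. The semidefinite kernel above is $o(1)$ at $(x,x)$ for $x\in X^\circ$, so (2) follows from the Cauchy--Schwarz inequality.
\end{proof}

The next proposition is a version, allowing a small thin part, of the estimate of Hwang and To \cite{HT} for curves near the diagonal.

\begin{prop}\label{prop:fixed}
For irreducible curves $Y\neq\Delta$ in $X^2$, we have $|(\wh t,Y)|\leq o(g)\deg Y$, uniformly in $Y$.
\end{prop}
\begin{proof}
We have $(\wh t,Y)=(\Delta,Y)-\deg Y\geq-\deg Y$, so only the upper bound needs proof.

On $\BH^2$, the function $\tanh(d/4)$ is the maximum of $|\phi(x)-\phi(y)|/2$ over the isomorphisms $\phi$ from $\BH$ to the unit disc. Hence $\log\tanh(d/4)$ is plurisubharmonic. Off the diagonal, $-dd^c\log\tanh(d/2)$ is the smooth form $c_\BH$ that is built from $\cB_\BH$ as $c_1(\wh t)$ is from $\cB$. So the smooth function
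$$\Psi_0=\log\tanh(d/4)-\log\tanh(d/2)=-\log\big(1+\operatorname{sech}(d/2)\big)$$
satisfies $dd^c\Psi_0\geq c_\BH$.

Fix $R\geq2$. Multiply $\Psi_0$ by a cutoff in $d$ passing from $1$ to $0$ on $[R,R+1]$. Multiply it also by a cutoff in $x$ with bounded derivatives, which is $1$ where the $(R+4)$-ball is embedded and is supported where the $(R+2)$-ball is embedded. We get a smooth function $\Psi$ on $X^2$, and
$$(\wh t,Y)=\int_Y\big(c_1(\wh t)-dd^c\Psi\big).$$

Let $x,y\in X^\circ$. If $d(x,y)\geq R$, the mean value inequality and the reproducing property give
$$|\cB(x,y)|^2\ll b(x)-\int_{d(x,z)\leq R-1}|\cB(x,z)|^2\,d\!\vol(z)\ll\exp(-R)+o(1),$$
and $dd^c\Psi=O(\exp(-R/2))$. If $d(x,y)\leq R$, use Lemma \ref{lem:good} (2) and $dd^c\Psi\geq c_\BH$. In both cases the integrand is at most $O(\exp(-R/2))+o(1)$ times the K\"ahler form of the product metric, whose integral over $Y$ is $O(g\deg Y)$.

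On the rest of $Y$, we have $\int|dd^c\Psi|\ll_R\vol(X_{R+1})\deg Y$. There also $\int|c_1(\wh t)|\leq o(g)\deg Y$, by $|\cB(x,y)|^2\leq b(x)b(y)$, the Cauchy--Schwarz inequality and Lemma \ref{lem:good} (1). As $R$ is arbitrary, the proposition follows.
\end{proof}

\subsection{Green functions}
The asymptotic $\varphi(G)\sim g$ is proved in \cite[Theorem 1.3]{JKSS} for several families, including congruence towers. We need the upper bound for all Shimura curves.

\begin{prop}\label{prop:phiarch}
We have $\varphi(G)\leq(1+o(1))g$, and $\varphi^{\mathsf L}(G)\geq-o(g)$ uniformly for contractions $\mathsf L$.
\end{prop}
\begin{proof}
Let $D$ be the positive hyperbolic Laplacian. For $\kappa>0$, let $G_\kappa\geq0$ be the kernel of $2\pi(D+\kappa)^{-1}$. On densities of mean zero, $G$ is the quadratic form of $2\pi D^{-1}$, and a general density $f$ is first replaced by $f-(\int f)b/g$. Since $\|b/g\|_2\ll g^{-1/2}$, the spectral gap gives
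$$|(G-G_\kappa)(f,f')|\ll\kappa\|f\|_2\|f'\|_2+\kappa^{-1}g^{-1/2}\Big(\big|{\textstyle\int}f\big|\,\|f'\|_2+\|f\|_2\big|{\textstyle\int}f'\big|\Big).$$
Apply this to the coordinates of $\mathsf L\rho$ and $\rho$ in an orthonormal basis. For both, the sum of the squared norms is $\ll\|b\|_2^2\ll g$, and the sum of the squared masses is at most $2g$. So
$$|\varphi^{\mathsf L}(G)-\varphi^{\mathsf L}(G_\kappa)|\ll\kappa g+\kappa^{-1}g^{1/2}.$$
As $\varphi^{\mathsf L}(G_\kappa)\geq0$ and $\kappa$ is arbitrary, the second assertion follows.

For the first, write $G_\kappa=\sum_{\gamma\in\Gamma}k(d(x,\gamma y))$, where $k$ is integrable on $\BH$ and $0\leq k(d)\leq-\log\tanh(d/2)$. Unfold $\varphi(G_\kappa)$ and note that $2|\cB(x,y)|^2\leq b(x)^2+b(y)^2$. The pairs with $d>R$ contribute $O(g\int_{d>R}k)$. Those with $d\leq R$ and $x\notin X^\circ$ contribute $o(g)$ by Lemma \ref{lem:good} (1). The others contribute at most $(1+o(1))g$, by Lemma \ref{lem:good} (2) and \eqref{eq:integrals}. Now let $R\to\infty$ and then $\kappa\to0$.
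\end{proof}

The following notation will be used at all places. Let $0<\ep<1$ be rational. For a nonzero section $s$ of $n\ep A$ vanishing to order exactly $nm$ along $\Delta$, put
\begin{equation}\label{eq:uw}
u=\frac1n\log\frac{\|s\|}{\|s\|_{\sup}}\leq0,\qquad w=(u+mG)|_\Delta.
\end{equation}
Thus $nw+\log\|s\|_{\sup}$ is the logarithm of the norm of the leading coefficient of $s$, a section of $n(\ep A-m\wh\Delta)|_\Delta$.

\begin{prop}\label{prop:Schwarz}
For $g$ large, $\int w\,d\mu\leq O(m+1)$ and $\varphi(-u)\geq(1.9m-O(\ep))g$.
\end{prop}
\begin{proof}
Since $A+\wh t$ is nef, $dd^c(u+mG)\geq-(m+1)c_1(A)$. For $x\in X^\circ$, let $\nu_x$ be the normalized volume on the unit ball about $x$. The spectral gap gives $G(\nu_x,\nu_x)\ll1$. So the sub-mean value inequality in both variables gives $w(x)\leq C(m+1)$ for an absolute constant $C$.

The function $f=\max(w-C(m+1),0)$ thus vanishes on $X^\circ$. By the spectral gap and the lower bound for $dd^cw$,
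$$\|f\|_2^2\ll\|\nabla f\|_2^2\ll(m+1)\int fb\,d\!\vol\leq(m+1)\|f\|_2\|b\|_2.$$
Hence $g\int f\,d\mu\ll(m+1)\|b\|_2^2$, and the first assertion follows.

Now let $x\in X^\circ$ and $d=d(x,y)\leq R$. In the disc model centered at the midpoint of $x$ and $y$, restrict $u$ to $z\mapsto(z,-z)$ for $|z|\leq\tanh(R/2)$. The restriction is nonpositive, has a singularity $m\log|z|$ at least, and becomes subharmonic after adding a function of size $O_R(\ep)$. So
$$u(x,y)\leq m\log\frac{\tanh(d/4)}{\tanh(R/2)}+O_R(\ep).$$
Use $u\leq0$ for all other pairs. By Lemma \ref{lem:good} and \eqref{eq:integrals}, the second assertion holds once $R$ is a large absolute constant.
\end{proof}

\section{Lower bound for the height}\label{sec:lower}

In this section, $X$ is a Shimura curve over a number field. By Theorem \ref{thm:known} (1), Section \ref{sec:arch} applies at every archimedean place. We first discuss reduction graphs, then construct an auxiliary section, and finally prove Theorem \ref{thm:heightintro}.

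\subsection{Reduction graphs}
Fix a finite place. Let $D$ be the positive Laplacian and $\cE$ the Dirichlet energy on $\Sigma$, so that $D_yG(x,\cdot)=\delta_x-\mu$. Put $\tau=\tau_v=\int G(x,x)\,d\mu$. Let $K_\Sigma\geq0$ be the canonical divisor of $\Sigma$. Admissibility of $\mu$ means that $G(x,x)=\tau-G(K_\Sigma,x)$ \cite{Zh93}. Hence
\begin{equation}\label{eq:K}
G(K_\Sigma,K_\Sigma)+\int G(x,x)\,dK_\Sigma=(2g-2)\tau,
\end{equation}
and both terms on the left are nonnegative. We have
\begin{equation}\label{eq:phitau}
g\tau\ll\varphi_v\leq2g\tau.
\end{equation}
The upper bound holds because $2G(x,y)\leq G(x,x)+G(y,y)$. For the lower bound, let $\ell$ be the length of $\Sigma$. By \cite[Theorem 1.3.1]{Zh10} and \eqref{eq:K},
$$4\varphi_v+\ell=\int G(x,x)\big((10g+2)\mu-K_\Sigma\big)\geq8g\tau,$$
and $\ell\ll\varphi_v$ by Cinkir's theorem \cite{Cin}.

Let $S\subset\Sigma$ be finite and nonempty. Let $G_S\geq0$ be the Green function vanishing on $S$. Then $D_yG_S(x,\cdot)=\delta_x-\eta^S_x$, where $\eta_x^S$ is a probability measure on $S$. Put
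$$a_S(x)=\int G_S(x,y)\,d\mu(y),\qquad\ol a_S=\int a_S\,d\mu=\cE(a_S),\qquad\mu_S=\int\eta_x^S\,d\mu(x),$$
so that $Da_S=\mu-\mu_S$. Define $\psi_S$ by
\begin{equation}\label{eq:psi}
G(x,y)=\psi_S(x,y)+G_S(x,y)-a_S(x)-a_S(y)+\ol a_S.
\end{equation}
Then $\psi_S=\sum f\otimes f$, where $f$ runs over an $\cE$-orthonormal basis of the functions of $\mu$-mean zero that are harmonic outside $S$. In particular,
$$D_y\psi_S(x,\cdot)=\eta_x^S-\mu_S,\qquad\cE(\psi_S(x,\cdot))=\psi_S(x,x)\leq G(x,x).$$
Below, random points are independent and distributed according to $\mu$.

\begin{lem}\label{lem:graph}
(1) We have $|\psi_S(x,y)|\leq G(x,x)+\tau$ and $\int G(x,x)\,d\mu_S\leq2\tau+g\ol a_S$.

(2) We have $\varphi(G_S)\geq\varphi_v-\varphi(\psi_S)$, and $\varphi^{\mathsf L}(G)\geq-\varphi(\psi_S)-4g\ol a_S$ for every contraction $\mathsf L$.

(3) If $S$ consists of $N$ random points, then $\BE\,\ol a_S\leq\tau/N$.

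(4) If $V$ contains $2g$ random points, then $\BE\,\varphi(\psi_V)\gg g\tau$.
\end{lem}
\begin{proof}
(1) The function $\psi_S(x,\cdot)$ has mean zero, is harmonic outside $S$, and differs from $G(x,\cdot)$ by a constant on $S$. So it is bounded by the oscillation of $G(x,\cdot)$. The oscillation of $G(x,\cdot)-G(z,\cdot)$ is the effective resistance between $x$ and $z$, whose mean over $z$ is $G(x,x)+\tau$. This gives the first bound. By \eqref{eq:K},
$$\int G(x,x)\,(\mu_S-\mu)=\cE\big(a_S,G(K_\Sigma,\cdot)\big)\leq(2g\tau\ol a_S)^{1/2},$$
which gives the second.

(2) Use \eqref{eq:psi}, the positivity of $G_S$ and $a_S$, and $|\tr(\mathsf L\rho(f)\rho(f))|\leq\tr\rho(f)^2$.

(3) Let $\nu$ be the empirical measure of the points. As $a_S$ vanishes on $S$, we have $\ol a_S=\int a_S(\mu-\nu)\leq(\ol a_SG(\nu,\nu))^{1/2}$. And $\BE\,G(\nu,\nu)=\tau/N$.

(4) Let $\rho'$ be a measure of total mass zero on $V$ with symmetric values in $\cA_v$. Its potential is harmonic outside $V$, so
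$$\varphi(\psi_V)\geq\tr\big(2G(\rho,\rho')-G(\rho',\rho')\big).$$
Write $\rho=f\mu$; then $\tr f^2\leq(\tr f)^2=4g^2$. Call the random points $x_i,x_i'$ for $1\le i\le g$, and take $\rho'=\frac cg\sum_if(x_i)(\delta_{x_i}-\delta_{x_i'})$ with $c>0$. We get
$$\BE\,\varphi(\psi_V)\geq2c\varphi_v-c^2(\varphi_v+8g\tau).$$
By \eqref{eq:phitau}, it suffices to take for $c$ a small absolute constant.
\end{proof}

If $V$ consists of points of type $2$, then $\psi_V$ defines an integrable metric on the trivial bundle on $X^2$, by Lemma \ref{lem:MA}. Put
$$\nu_V=2\sum_{x\in V}\delta_{(x,x)}+2\mu_V\otimes\mu_V.$$

\begin{lem}\label{lem:perturb}
Let $S\subset V$ consist of points of type $2$, let $\lambda\geq0$, and let $M=\wh t+\lambda\psi_V$. Then $c_1(M)^2$ is supported on $\Sigma^2$ and is at most $\lambda^2\nu_V$. Moreover,
\begin{align}
\int G_S\,c_1(M)^2&\leq-\varphi(G_S)-2\lambda\varphi(\psi_V)+4\lambda g\int\psi_V(x,x)\,d\mu+\lambda^2\int G_S\,d\nu_V,\label{eq:GS}\\
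-\int a_S(y)\,c_1(M)^2&\leq2g\ol a_S+\lambda^2(2\tau+g\ol a_S).\label{eq:aS}
\end{align}
\end{lem}
\begin{proof}
By Lemma \ref{lem:MA}, the only terms of $c_1(M)^2$ or of $c_1(\lambda\psi_V)^2$ that can be positive are the masses
$$2\lambda^2(\delta_{xy}-\mu_V(x))(\delta_{xy}-\mu_V(y))$$
at the points $(x,y)\in V^2$. So both measures are at most $\lambda^2\nu_V$.

Let $P$ be the projector onto harmonic $1$-forms. Write $G_S=\sum f_i\otimes f_i$ with the $df_i$ orthonormal. They lie in $\ker P$, and $P(f_i\,df)=-P(f\,df_i)$. So Lemma \ref{lem:MA} gives
\begin{align*}
\int G_S\,c_1(\wh t)c_1(f\otimes f)&=2\sum_i\|P(f_i\,df)\|^2\\
&\leq2\|Pf(1-P)\|_{\rm HS}^2=\tr\rho(f^2)-\tr\rho(f)^2.
\end{align*}
Summing over the basis defining $\psi_V$, we get $2g\int\psi_V(x,x)\,d\mu-\varphi(\psi_V)$ on the right. This proves \eqref{eq:GS}.

The Deligne pairing of $M$ with itself along either projection is
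\begin{equation}\label{eq:Deligne}
-2\theta-\lambda^2\psi_V(x,x),
\end{equation}
by \eqref{eq:LTT}, the flatness of $\wh t$ on fibers, and $\cE(\psi_V(x,\cdot))=\psi_V(x,x)$. So the left side of \eqref{eq:aS} equals $2g\ol a_S+\lambda^2\int\psi_V(x,x)(\mu_S-\mu)$. Now use Lemma \ref{lem:graph} (1).
\end{proof}

\subsection{An auxiliary section}
Put
$$\Lambda=\theta^2+g+g\sum_{v\nmid\infty}\tau_v.$$

Let $u,w$ be as in \eqref{eq:uw} at a finite place. We write $u(x,y)$ for the restriction of $u$ to $\Sigma^2$. It is finite and continuous, also for $x=y$. For $x\in\Sigma$, restrict $s$ to the fiber of $\pr_1$ over $x$, a curve with skeleton $\Sigma$. By the Poincar\'e--Lelong formula, $D_y(-u(x,\cdot))+\ep g\mu$ is the retraction to $\Sigma$ of $\frac1n\dv s$ on that fiber. This and the maximum principle give
\begin{equation}\label{eq:PL}
D_y(-u(x,\cdot))\geq m\delta_x-\ep g\mu,\qquad w(x)\leq u(x,x)+mG(x,x).
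\end{equation}
The same holds with the variables exchanged.

Since $\theta$ is nef, the induction formula on $X$ shows that a nonzero global section $\ol s$ of $n(\ep A-m\wh\Delta)|_\Delta$ satisfies
\begin{equation}\label{eq:Liouville}
\frac gn\sum_v\int\log\|\ol s\|_v\,d\mu\geq-\theta\cdot(\ep A-m\wh\Delta)|_\Delta\geq-2(m+1)\theta^2.
\end{equation}

\begin{prop}\label{prop:section}
Fix $\ep$. For $g$ large, after enlarging $K$, some $n\ep A$ has a nonzero section $s$ with the following properties.

(1) We have $\frac1n\dv s=m\Delta+Y+Z$, where $Y$ is effective and does not contain $\Delta$, the curve $nZ\neq\Delta$ is irreducible, $m\geq1$, and $m+\deg Y\ll\ep^{-2}$.

(2) The number $\gamma=\frac1n\sum_v\log\|s\|_{v,\sup}$ is at most $\ep\Lambda/g$.

(3) We have $-g\sum_{v\nmid\infty}\int u(x,x)\,d\mu\ll m\Lambda$ and $-g\sum_v\iint u\,d\mu\,d\mu\ll\ep\Lambda$.
\end{prop}
\begin{proof}
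In this proof $X$ is fixed, $n$ is sufficiently divisible, and $o(\cdot)$ refers to $n\to\infty$. Let $\cF^j\subset H^0(X^2,n\ep A)$ be the space of sections vanishing to order at least $j$ along $\Delta$. Give these spaces the supremum norms, and their quotients the quotient norms. We use arithmetic degrees and slopes as in \cite{Gau}. Passing to hermitian norms, or between slopes and successive minima, changes logarithms of norms by $o(n)$.

The bundle $A$ is nef, and ample on the generic fiber. By the arithmetic Nakai--Moishezon theorem \cite[(1.7), (1.8)]{Zh95}, $\cF^0$ is spanned by sections with $\sum_v\log\|\cdot\|_v\leq o(n)$. So every quotient of $\cF^0$ has degree at least $-o(n^3)$.

For $j<n$, taking leading coefficients shows that $\dim\cF^j/\cF^{j+1}\ll ng$. Take a nonzero element of this quotient, lift it at each place, and apply Proposition \ref{prop:Schwarz} or \eqref{eq:PL} to the lift. By \eqref{eq:Liouville}, the element has $\sum_v\log\|\cdot\|_v\geq-O(n\Lambda/g)$. Minkowski's theorem then gives
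$$\wh\deg\,\cF^0/\cF^n\leq O(n^3\Lambda).$$

Let $\mathcal U\subset\cF^n$ be the step of the Harder--Narasimhan filtration with slopes at least $-n\ep\Lambda/(2g)$. Then
$$-o(n^3)\leq\wh\deg\,\cF^0/\mathcal U\leq O(n^3\Lambda)-\frac{n\ep\Lambda}{2g}\dim\cF^n/\mathcal U.$$
Hence $\mathcal U$ has codimension $O(n^2g/\ep)$ in $\cF^0$, whose dimension is $\sim(n\ep g)^2$.

Let $n(m\Delta+Y)$ be the fixed part of the linear system $\mathcal U$, and let $(nd_1,nd_2)$ be its bidegree. A line bundle of bidegree $(k_1,k_2)$ on $X^2$, with $k_i\geq0$, has at most $(k_1+1)(k_2+1)$ independent sections. So
$$(\ep g-d_1)(\ep g-d_2)\geq(\ep g)^2-O(g/\ep),$$
and therefore $d_1,d_2\ll\ep^{-2}$. For $g$ large, $\dim\mathcal U\gg n^2$, whereas a subsystem composed with a pencil has dimension $O(ng)$. By Bertini's theorem, the general member of the moving part is irreducible and different from $\Delta$.

The space $\mathcal U$ has a basis of sections of norm at most $1$ at the finite places and at most $\exp(n\ep\Lambda/(2g)+o(n))$ at the infinite places. The combinations of these with roots of unity as coefficients are Zariski dense in $\mathcal U$. So one of them satisfies (1) and (2).

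The first bound in (3) follows from \eqref{eq:Liouville} for the leading coefficient of $s$, together with (2), \eqref{eq:PL} and Proposition \ref{prop:Schwarz}. For the second, \eqref{eq:ind} and the nefness of $\theta$ give
$$-g^2\sum_v\iint u\,d\mu\,d\mu\leq(\ep A+\gamma)\cdot\pr_1^*\theta\cdot\pr_2^*\theta=2\ep g\theta^2+\gamma g^2.\qedhere$$
\end{proof}

\subsection{Proof of the lower bound}
We prove Theorem \ref{thm:heightintro} in the following more precise form.

\begin{thm}\label{thm:height}
(1) For $g$ large, $h(X)\gg\Lambda$.

(2) We have $\sum_v\varphi^{\mathsf L_v}(G_v)\geq-o(\Lambda)$, uniformly for all choices of contractions $\mathsf L_v$.
\end{thm}

Fix $\ep$ and $\lambda\geq0$, and let $s$ be as in Proposition \ref{prop:section}. At each place of bad reduction, choose finite nonempty sets $S\subset V\subset\Sigma$ of points of type $2$. Let $\sum'$ denote the sum over these places, and put $\Lambda'=\Lambda+g^2\sum'\ol a_S$. Let $M$ be obtained from $\wh t$ by adding $\lambda\psi_V$ at each of them.

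\begin{lem}\label{lem:YZ}
We have $M^2|_Y+M^2|_Z\leq o(\Lambda')$, uniformly in the sets $S$ and $V$.
\end{lem}
\begin{proof}
Let $C\subset X^2$ be an irreducible curve, so that $(A,C)=g\deg C$. Apply Theorem \ref{thm:Hodge} (1) on its normalization to the combination of $M$ and $A$ of degree $0$. Since $A^2|_C\geq0$, we get
\begin{equation}\label{eq:onC}
M^2|_C\leq\frac{2(\wh t,C)}{g\deg C}\,(M\cdot A)|_C.
\end{equation}

Let $T\in E$ be induced by $C$; its operator norm on $H^1(X,\BR)$ is at most $\deg C$. The bundle $\cO(C)$ underlies some $\wh T+\pr_1^*L+\pr_2^*L'$. As $c_1(\wh t)c_1(A)=0$, formulas \eqref{eq:ind}--\eqref{eq:LLT} give $(\wh t\cdot A)|_C=-4\theta\cdot\theta_T$. This has absolute value at most $4\theta^2\deg C$. By Lemma \ref{lem:graph} (1), also $|\int_C\psi_V\,c_1(A)|\leq2g\tau_v\deg C$. Thus
\begin{equation}\label{eq:MA}
|(M\cdot A)|_C|\ll_\lambda\Lambda\deg C.
\end{equation}
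Since $\deg Y\ll_\ep1$, Proposition \ref{prop:fixed} with \eqref{eq:onC} and \eqref{eq:MA} gives $M^2|_Y\leq o(\Lambda)$.

For $Z$ we need a better bound than \eqref{eq:MA}. The divisor $\frac1n\dv s$ induces $T=0$, so $\wh t\cdot A$ vanishes on it. By the Poincar\'e--Lelong formula, the integral of $\psi_V\,c_1(\pr_1^*\theta)$ over it is
$$g\iint-u(x,y)\,(\eta_x^V-\mu_V)(dy)\,d\mu(x)\leq g\int\big(-u(x,x)+\ep g\,a_V(x)\big)\,d\mu.$$
Here we used that $u\leq0$, and that $-u(x,\cdot)+\ep g\,a_V$ is superharmonic outside $V$. The same bound holds for $\pr_2$, and $a_V\leq a_S$. Now use Proposition \ref{prop:section} (3), and subtract the contribution of $m\Delta+Y$ by \eqref{eq:MA}. We obtain $(M\cdot A)|_Z\leq O_{\ep,\lambda}(\Lambda')$.

Finally, $(\wh t,Z)=2gm-(\wh t,Y)$ is positive and $O_\ep(g)$, while $\deg Z\sim2\ep g$. So \eqref{eq:onC} gives $M^2|_Z\leq O_{\ep,\lambda}(\Lambda'/g)$.
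\end{proof}

\begin{prop}\label{prop:key}
For $g$ large in terms of $\ep$ and $\lambda$,
\begin{equation}\label{eq:key}
\begin{split}
4\theta^2-1.9g&-{\sum}'\big(\varphi_v-\varphi(\psi_S)+2\lambda\varphi(\psi_V)\big)\\
&\geq-\frac{2\lambda^2}m{\sum}'\sum_{x\in V}\big(-u(x,x)+\ep g\,a_S(x)\big)-O\big(\ep(1+\lambda^2)\Lambda'\big).
\end{split}
\end{equation}
\end{prop}
\begin{proof}
By \eqref{eq:ind},
$$(\ep A+\gamma)\cdot M^2=mM^2|_\Delta+M^2|_Y+M^2|_Z-\sum_v\int u\,c_1(M)^2.$$
By \eqref{eq:Deligne} and Proposition \ref{prop:section} (2), the left side is at least $-O(\ep(1+\lambda^2)\Lambda)$. We bound the terms on the right from above. Those involving $Y$ and $Z$ are covered by Lemma \ref{lem:YZ}. On the diagonal,
$$M^2|_\Delta\leq4\theta^2-4\lambda g{\sum}'\int\psi_V(x,x)\,d\mu,$$
because the omitted term is minus an energy. At an archimedean place,
$$-\int u\,c_1(M)^2=-\varphi(-u)\leq-(1.9m-O(\ep))g$$
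by Proposition \ref{prop:Schwarz}. At a place of good reduction, this term is nonpositive.

At a place of bad reduction, put
$$z(x,y)=-u(x,y)-mG_S(x,y)+\ep g\,a_S(y).$$
By \eqref{eq:PL}, $z(x,\cdot)$ is superharmonic outside $S$. It is nonnegative on $S$, so $z\geq0$. Hence $\int z\,c_1(M)^2\leq\lambda^2\int z\,d\nu_V$ by Lemma \ref{lem:perturb}. Adding $m$ times \eqref{eq:GS} and $\ep g$ times \eqref{eq:aS}, we get
\begin{align*}
-\int u\,c_1(M)^2\leq{}&m\Big(-\varphi(G_S)-2\lambda\varphi(\psi_V)+4\lambda g\int\psi_V(x,x)\,d\mu\Big)\\
&+\lambda^2\int\big(-u+\ep g\,a_S(y)\big)\,d\nu_V+O\big(\ep(1+\lambda^2)(g\tau_v+g^2\ol a_S)\big).
\end{align*}
By superharmonicity in each variable,
$$\iint\big(-u+\ep g\,a_S(y)\big)\,d\mu_V\,d\mu_V\leq-\iint u\,d\mu\,d\mu+3\ep g\,\ol a_S.$$
By Proposition \ref{prop:section} (3), the sum of these terms over $v$ is $O(\ep\Lambda')$.

Now add everything up. The integrals of $\psi_V(x,x)$ cancel. Dividing by $m\geq1$ and using Lemma \ref{lem:graph} (2), we get \eqref{eq:key}.
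\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Fix a small rational $\beta>0$ and take $\ep=\beta^2$. At each bad place, let $S$ consist of $\lceil\beta g\rceil$ random points. Let $V$ be either $S$, or $S$ together with $2g$ further random points, and let $N$ be the number of points drawn for $V$. If the sum over $x\in V$ is taken with multiplicity, \eqref{eq:key} remains true and its terms are continuous in the points. So it holds for all samples, and we may take expectations.

By Lemma \ref{lem:graph} (3), $\BE\,\Lambda'\leq2\Lambda/\beta$. With Proposition \ref{prop:section} (3), we obtain
\begin{equation}\label{eq:mean}
\begin{split}
4\theta^2-1.9g-{\sum}'\big(\varphi_v&-\BE\,\varphi(\psi_S)+2\lambda\,\BE\,\varphi(\psi_V)\big)\\
&\geq-O\big(\lambda^2N/g+\beta(1+\lambda^2)\big)\Lambda.
\end{split}
\end{equation}

First take $V=S$ and $\lambda=\beta^{-1/2}$. The right side is $-O(\Lambda)$, so
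\begin{equation}\label{eq:low}
{\sum}'\BE\,\varphi(\psi_S)\ll\beta^{1/2}\Lambda.
\end{equation}
By Lemma \ref{lem:graph} (2) and (3), it follows that
$${\sum}'\varphi^{\mathsf L_v}(G_v)\geq-O\big(\beta^{1/2}+(\beta g)^{-1}\big)\Lambda.$$
The places of good reduction contribute $0$, and the archimedean ones are covered by Proposition \ref{prop:phiarch}. As $\beta$ is arbitrary, (2) is proved.

Next take the larger $V$, and $\lambda\leq1$. Put $Q=\Lambda-\theta^2=g+g\sum'\tau_v$. By \eqref{eq:h} and Proposition \ref{prop:phiarch},
$$h(X)\geq4\theta^2-1.1g-{\sum}'\varphi_v.$$
If $\theta^2\geq Q$, this and \eqref{eq:phitau} give $h(X)\geq4\theta^2-2Q\geq\Lambda$. Otherwise $Q\geq\Lambda/2$. Then \eqref{eq:mean}, \eqref{eq:low} and Lemma \ref{lem:graph} (4) give absolute constants $c,C>0$ with
$$h(X)\geq0.8g+2\lambda{\sum}'\BE\,\varphi(\psi_V)-C(\lambda^2+\beta^{1/2})\Lambda\geq(c\lambda-C\lambda^2-C\beta^{1/2})\Lambda.$$
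Choosing first $\lambda$ and then $\beta$ small proves (1).
\end{proof}

\section{Rank in the Griffiths group}\label{sec:rank}

In this section, we decompose $\Delta_e$ under the endomorphisms of the Jacobian of a Shimura curve and prove Theorem \ref{thm:main}.

\subsection{Endomorphisms and algebraically trivial cycles}
Let $H=H^1(X,\BC)$. The curve $X$ is dominated by a component of an adelic Shimura curve for $B^\times$. By multiplicity one, the first cohomology of that curve is a direct sum of pairwise distinct simple Hecke modules, each tensored with a plane of Hodge type $(1,0),(0,1)$; see \cite[Chapter 3]{YZZ}. Its Hodge group therefore lies in the norm one group of the commutant of the Hecke algebra, which over $\BC$ is a product of copies of $\SL_2$.

So each irreducible constituent of $H$ under the Hodge group is either a nontrivial character or a plane $W_\alpha$ on which the group acts through all of $\SL(W_\alpha)$. Since the $W_\alpha$ are symplectic and the characters are not self-dual,
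$$E=E_{\rm cm}\times\prod_\alpha\mathrm M_{m_\alpha}(\BR).$$
Here $\alpha$ runs over the isomorphism classes of planes, $E_{\rm cm}$ is a product of complex matrix algebras, and $*$ is the conjugate transpose. By Goursat's lemma, the derived group of the complexified Hodge group is $\prod_\alpha\SL(W_\alpha)$.

The diagonal matrix units give orthogonal symmetric idempotents $p_1,\dots,p_g$ of trace $2$ with sum $1$. Each $E_i=p_iEp_i$ is $\BR$ or $\BC$. We regard $\alpha$ as a subset of $\{1,\dots,g\}$ of size $m_\alpha$ and call it a \emph{block}. Write $p_{ij}$, for $i,j\in\alpha$, for its matrix units, and put $p_\alpha=\sum_{i\in\alpha}p_i$. On the sum of the characters, the Weil operator commutes with the Hodge group. It defines a central element $I\in E_{\rm cm}$ with $I^*=-I$.

Let $\sigma_{12}$ exchange the first two factors of $X^3$, and define the correspondence
$$\Omega_{12}=I\otimes I\otimes1+\frac13\sum_\alpha\Big(p_\alpha\otimes p_\alpha\otimes1+2\sum_{i,j\in\alpha}(p_{ij}\otimes p_{ji}\otimes1)\sigma_{12}\Big).$$
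Define $\Omega_{13}$ and $\Omega_{23}$ in the same way, and put
$$\Xi=1\otimes1\otimes1-\Omega_{12}-\Omega_{13}-\Omega_{23}.$$

\begin{lem}\label{lem:alg}
If $z$ is an algebraically trivial $1$-cycle on $X^3$ with real coefficients, then $\pair{\Delta_e,\Xi z}=0$.
\end{lem}
\begin{proof}
Let $\mathsf C$ be the Weil operator on $H$. A sub-Hodge structure of $H^{\otimes3}$ of type $(2,1),(1,2)$ is killed by $1-\mathsf C_1\mathsf C_2-\mathsf C_1\mathsf C_3-\mathsf C_2\mathsf C_3$. Being stable under the Hodge group, it is also killed by the average of the conjugates of this operator under $\prod_\alpha\mathrm{SU}(W_\alpha)$.

The average of $\mathsf C$ on $W_\alpha$ is $0$. The average of $\mathsf C\otimes\mathsf C$ on $W_\alpha\otimes W_\alpha$ is $\frac13(1-2\,\mathrm{sw})$, where $\mathrm{sw}$ exchanges the two factors. Now $\sigma_{12}$ acts on $H\otimes H$ as minus the exchange, and $\sum p_{ij}\otimes p_{ji}$ exchanges the multiplicity spaces. So the averaged operator is $\Xi$.

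We may assume that $z=\Theta z_0$, where $z_0$ is a divisor of degree $0$ on a curve $C$ and $\Theta$ is a correspondence from $C$ to $X^3$. By the above, $\Xi\Theta$ kills $H^1(C)$. Expand its coefficients in a basis of $\BR$ over $\BQ$; each rational term then kills $H^1(C)$. The transposes of these terms induce the zero map from the intermediate Jacobian of $X^3$ to the Jacobian of $C$. So $(\Xi\Theta)^t\Delta_e=0$ in $\mathrm{Pic}^0(C)\otimes\BR$. By functoriality of the height pairing \cite{Kun,Zh10},
$$\pair{\Delta_e,\Xi z}=\pair{(\Xi\Theta)^t\Delta_e,z_0}=0.\qedhere$$
\end{proof}

\subsection{Heights of the components}
For a symmetric idempotent $p$, put $A_p=\pr_1^*\theta_p+\pr_2^*\theta_p$. If $U^*U=UU^*=p$, then $A_p\pm\wh U$ is nef, since it comes from the semipositive form $\frac12|Ux\mp py|^2$ on $J^2$.

\begin{lem}\label{lem:zero}
If $p$ is a symmetric idempotent of trace $2$, then $\theta_p^2=0$.
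\end{lem}
\begin{proof}
We have $\theta_p^2\geq0$. On the other hand, by \eqref{eq:LTT},
$$0\leq(A_p+\wh p)^3+(A_p-\wh p)^3=2A_p^3+6A_p\cdot\wh p^{\,2}=12\theta_p^2-24\theta_p^2.\qedhere$$
\end{proof}

Put $\theta_i=\theta_{p_i}$ and $q_i=-(\theta_i-\theta/g)^2$. By Lemma \ref{lem:zero} and Theorem \ref{thm:Hodge} (1),
\begin{equation}\label{eq:q}
\sum_iq_i=\theta^2/g,\qquad\theta_i\cdot\theta_j\leq q_i+q_j,\qquad\pair{\theta_i-e,\theta_i-e}_\NT\leq q_i.
\end{equation}
For $T=\sum_kT_k\in\bigoplus_kE_k$, put
$$\|T\|_j^2=\sum_k|T_k|^2(q_j+q_k).$$

\begin{lem}\label{lem:sieve}
Let $U\in E_j$ with $|U|=1$, and let $T,T'\in\bigoplus_kE_k$. Then
$$|\wh U\cdot\wh T\cdot\wh{T'}|\leq10\|T\|_j\|T'\|_j.$$
\end{lem}
\begin{proof}
By polarization we may assume that $T=T'$. Write $A_j=A_{p_j}$ and $c=\frac12\tr(T^*U)$. Then $(\wh T\pm cA_j,A_j\pm\wh U)=0$, so Theorem \ref{thm:Hodge} (2) gives
$$(\wh T\pm cA_j)^2\cdot(A_j\pm\wh U)\leq0.$$
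By Lemma \ref{lem:zero} and \eqref{eq:LTT}, $A_j^3=A_j\cdot\wh T\cdot\wh U=0$. Therefore
$$|\wh U\cdot\wh T^2|\leq-A_j\cdot\wh T^2+2|c|\,|A_j^2\cdot\wh T|+c^2|A_j^2\cdot\wh U|.$$
The first term is $4\sum_k|T_k|^2\theta_j\cdot\theta_k\leq4\|T\|_j^2$. By \eqref{eq:LLT} and \eqref{eq:q}, the other two add up to at most $6q_j\max_k|T_k|^2$.
\end{proof}

\begin{cor}\label{cor:sieve}
(1) For any $U_i,U_i',U_i''\in E_i$ of absolute value $1$,
$$\sum_{i,j,k}\big(\wh U_i\cdot\wh U'_j\cdot\wh U''_k\big)^2\leq(50\,\theta^2/g)^2.$$

(2) For $\eta>0$,
$$\sum_{m_\alpha\leq\eta g}\big|3\wh p_\alpha^{\,2}\cdot\wh t-2\wh p_\alpha^{\,3}\big|\leq60\,\eta^{1/2}\theta^2.$$
\end{cor}
\begin{proof}
(1) At the cost of a factor $6$, we sum only over $q_i\geq q_j\geq q_k$. For fixed $i$ and $j$, Lemma \ref{lem:sieve} and duality bound the sum over $k$ by $400q_iq_j$. Now use \eqref{eq:q}.

(2) The term for $\alpha$ is the absolute value of $\sum_{j\in\alpha}\wh p_j\cdot\wh p_\alpha\cdot(3\wh t-2\wh p_\alpha)$. So it is at most $30\sum_{j\in\alpha}\|p_\alpha\|_j\|1\|_j$. Summed over all $j$ in these blocks, $\|p_\alpha\|_j^2$ gives at most $2\eta\theta^2$ and $\|1\|_j^2$ gives at most $2\theta^2$. Apply the Cauchy--Schwarz inequality.
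\end{proof}

Large blocks and the factors with complex multiplication are handled by the next lemma. Put
$$\Phi_\alpha=\wh t\cdot\Big(\wh p_\alpha^{\,2}+2\sum_{i,j\in\alpha}\wh p_{ij}\cdot\wh p_{ji}\Big).$$

\begin{lem}\label{lem:Casimir}
For any set of blocks, $3\wh t\cdot\wh I^2+\sum_\alpha\Phi_\alpha\leq o(\Lambda)$.
\end{lem}
\begin{proof}
Apply \eqref{eq:tTT} to each term. The terms $\theta_T\cdot\theta_{T'}$ add up to $0$. Indeed, $\theta_I=0$ because $I^*=-I$. And Lemma \ref{lem:zero} gives $(\sum_{i,j\in\alpha}y_iy_j\theta_{p_{ij}})^2=0$ for all real $y_i$. Averaging over a standard Gaussian vector $y$, we get
$$\theta_{p_\alpha}^2+2\sum_{i,j\in\alpha}\theta_{p_{ij}}\cdot\theta_{p_{ji}}=0.$$
Since $\sum p_{ij}^*p_{ji}=\sum p_{ij}p_{ji}^*=p_\alpha$, the second line of \eqref{eq:tTT} contributes $O(\theta^2/g)$ in total. By \eqref{eq:TT}, the local terms add up to $-3\sum_v\varphi^{\mathsf L}(G_v)$, where
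$$\mathsf L(x)=IxI^*+\frac13\sum_\alpha\Big(p_\alpha xp_\alpha+2\sum_{i,j\in\alpha}p_{ij}xp_{ij}\Big).$$
By Theorem \ref{thm:height} (2), it remains to check that $\mathsf L$ is a contraction at every place.

Every nonzero symmetric idempotent of $\cA_v$ has trace at least $2$. So $p_i\cA_vp_i$ is a real division algebra, and $p_\alpha\cA_vp_\alpha$ is the algebra of $m_\alpha\times m_\alpha$ matrices over it. Embed the division algebra in the Hamilton quaternions. For a hermitian matrix $x$, the sum $\sum p_{ij}xp_{ij}$ is the transpose of $x$, that is, its entrywise conjugate $\ol x$. Now
$$x+2\ol x=\mathbf ix\mathbf i^*+\mathbf jx\mathbf j^*+\mathbf kx\mathbf k^*.$$
Thus $\mathsf L$ first compresses to orthogonal corners of $\cA_v$ and then averages unitary conjugations on each of them. So it is a contraction.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
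By Theorem \ref{thm:height} (1), for $g$ large we have $h(X)\geq c_0\Lambda\geq c_0\theta^2$, with $c_0>0$ absolute. Fix $\eta>0$ with $60\eta^{1/2}\leq c_0/2$. Call a block \emph{small} if $m_\alpha\leq\eta g$, and \emph{large} otherwise.

Let $z_{ijk}=(p_i\otimes p_j\otimes p_k)\Delta_e$, and let $\cN$ be the set of triples for which $z_{ijk}$ is nonzero in $\Griff(X^3)\otimes\BR$. These classes lie in the images of orthogonal idempotents. So they are linearly independent, and $|\cN|\leq r(X)$. Divide the triples into three types:
\begin{itemize}
\item[(I)] two of the three entries lie in the same small block;
\item[(II)] two of the three entries lie in the same large block;
\item[(III)] all other triples.
\end{itemize}

Suppose that $\cN$ contains a triple of type (II), say $(i,j,k)$ with $i,j\in\alpha$. For $i',j'\in\alpha$, the class $(p_{i'i}\otimes p_{j'j}\otimes p_k)\Delta_e$ is nonzero, since $p_{ii'}\otimes p_{jj'}\otimes1$ maps it to $z_{ijk}$. These classes are again independent. So $r(X)\geq\eta^2g^2$, and we are done.

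Assume from now on that $\cN$ contains no such triple. Write $h(X)=h_{\rm I}+h_{\rm II}+h_{\rm III}$, by summing $\pair{\Delta_e,z_{ijk}}$ over each type. By Theorem \ref{thm:Zhang}, inclusion--exclusion and Corollary \ref{cor:sieve} (2),
$$h_{\rm I}=\sum_{\alpha\text{ small}}\big(3\wh p_\alpha^{\,2}\cdot\wh t-2\wh p_\alpha^{\,3}\big)\leq c_0\Lambda/2.$$
The sum of the $z_{ijk}$ of type (II) is algebraically trivial and invariant under permutations of the factors. Applying Lemma \ref{lem:alg} to it gives
$$h_{\rm II}=\sum_{\alpha\text{ large}}\Phi_\alpha.$$

On a component of type (III), only the terms of the $\Omega$'s involving $I$ act. Thus, with $I_i=Ip_i$,
$$\pair{\Delta_e,\Xi z_{ijk}}=\wh p_i\wh p_j\wh p_k-\wh I_i\wh I_j\wh p_k-\wh I_i\wh p_j\wh I_k-\wh p_i\wh I_j\wh I_k.$$
Every triple with two entries belonging to $E_{\rm cm}$ has type (III). So the sum of these numbers over all triples of type (III) is $h_{\rm III}-3\wh t\cdot\wh I^2$. By Lemma \ref{lem:alg}, they vanish outside $\cN$. Each $I_i$ is $0$ or has absolute value $1$, so Corollary \ref{cor:sieve} (1) and the Cauchy--Schwarz inequality give
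$$h_{\rm III}\leq3\wh t\cdot\wh I^2+200\,|\cN|^{1/2}\theta^2/g.$$

Adding the three contributions and using Lemma \ref{lem:Casimir}, we find
$$c_0\Lambda\leq h(X)\leq\big(c_0/2+o(1)+200\,|\cN|^{1/2}/g\big)\Lambda.$$
Hence $r(X)\geq|\cN|\gg g^2$.
\end{proof}

\appendix
\section{Measures at finite places}

We compute the measures on $X^2$ used in Sections \ref{sec:heights} and \ref{sec:lower}. The method is that of Zhang \cite[Section 3]{Zh10}, who treats the diagonal.

\subsection{Bilinear metrics}
Fix a finite place and keep the notation of Section \ref{ss:local}. The product $\Sigma^2$ is the skeleton of the analytification of $X^2$, and we pull back functions on it by the retraction. Let $\psi$ be a finite sum of functions $f(x)f'(y)$, where $f$ and $f'$ are piecewise affine on $\Sigma$ with break points of type $2$. Let $D_1\psi(x,y)$ be the mass of $D\psi(\cdot,y)$ at $x$, and define $D_2\psi$ symmetrically.

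\begin{lem}\label{lem:MA}
The function $\psi$ defines an integrable metric. For $T\in E$, the measure $c_1(\wh T+\psi)^2$ is supported on $\Sigma^2$ and equals
$$-2\big(\pair{T\xi(x),\xi(y)}-\partial_x\partial_y\psi\big)^2dx\,dy+\sum_{x,y}\big(2D_1\psi\,D_2\psi-\tr(T\pi_xT^*\pi_y)\big)\delta_{(x,y)}.$$
\end{lem}
\begin{proof}
Choose a semistable model $\mathcal X$ with smooth components, whose vertices include the break points. We use the description of canonical metrics by Raynaud uniformization \cite{BL,Gub}. Locally over $\Sigma^2$, it writes $\wh T$ as the sum of two terms. The first is a model bundle $\mathcal P$ on $\mathcal X^2$, pulled back from the Poincar\'e bundle of the abelian part. The second is a function $\Psi_T$ on $\Sigma^2$, harmonic in each variable, with $\partial_x\partial_y\Psi_T=-\pair{T\xi(x),\xi(y)}$. So $\Psi=\Psi_T+\psi$ has the form $\kappa xy+\text{affine}$ on each product of edges, and $D_i\Psi=D_i\psi$.

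After a ramified base change, subdivide the edges into segments of equal length $\delta$, so that the model becomes regular. In its square, blow up the products of two nodes. The special fiber then consists of a quadric of multiplicity $2$ for each small square, and a blow-up of the product $X_x\times X_y$ of two components for each pair of vertices $(x,y)$. Interpolating $\Psi$ linearly from the corners and centers of the small squares gives a model metric.

These metrics converge uniformly to $\wh T+\psi$ as $\delta\to0$. Let $q$ be a continuous function on $\Sigma$ whose second derivative is the same large constant on every original edge. Adding the interpolation of $q(x)+q(y)$ makes the interpolations convex on each product of original edges. Adding further a fixed, sufficiently ample bundle on $\mathcal X^2$ makes the metrics semipositive. The same applies to the added terms alone. So the limit is integrable and the measures converge; compare \cite[Section 3.4]{Zh10}.

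It remains to compute self-intersections on the components. On a quadric, the bidegree is $(\kappa\delta/2,-\kappa\delta/2)$. With the multiplicity, this contributes $-\kappa^2\delta^2$. On the blow-up of $X_x\times X_y$, the degrees on general fibers are $-D_1\psi$ and $-D_2\psi$. The degree on the exceptional curve belonging to an adjacent square is $\pm\kappa\delta/2$. The class of $\mathcal P$ is orthogonal to fibers and exceptional curves, and has square $-\tr(T\pi_xT^*\pi_y)$. So this component contributes
$$2D_1\psi\,D_2\psi-\tr(T\pi_xT^*\pi_y)-\sum\kappa^2\delta^2/4,$$
where the sum runs over the adjacent squares. Each small square thus accounts for a total mass $-2\kappa^2\delta^2$. Letting $\delta\to0$ proves the lemma.
\end{proof}

\end{document}
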